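# Global solutions of quasilinear multispeed Klein–Gordon systems in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small data global existence and scattering for quasilinear Klein–Gordon systems on $\mathbb R^{1+2}$, for all masses and speeds outside an explicit algebraic set. The nonlinearity needs no null structure or symmetry. The data need angular regularity, but only logarithmic decay in $L^2$. For semilinear systems, we determine exactly the masses and speeds for which this conclusion holds for every nonlinearity.

## 1. Introduction

Let $b_\alpha,c_\alpha>0$ for $1\le\alpha\le d$. For $u:\mathbb R^{1+2}\to\mathbb R^d$, write $\partial_0=\partial_t$ and $\mathbf u=(u,\partial_tu,\nabla u)$. We study
$$(\partial_t^2-c_\alpha^2\Delta+b_\alpha^2)u_\alpha=\sum_{j=0}^2\sum_{k=1}^2\big(G^{jk}(\mathbf u)\partial_j\partial_ku\big)_\alpha+Q_\alpha(\mathbf u).\tag{1.1}$$
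The $G^{jk}$ are smooth real matrices vanishing at $0$, and $Q$ is smooth and vanishes to second order at $0$.

### Previous results

In three dimensions, the multispeed problem was solved by Deng [De], after work of Germain [Ge] and Ionescu–Pausader [IP]. In two dimensions, a single equation was treated in [ST, OTT], and systems with one common speed in [DFX].

Several speeds in two dimensions are much harder. Time resonances form hypersurfaces, and even the borderline decay rate $1/t$ can fail [BG]. Deng [De, §1.2.6] stated the expectation that global existence and scattering nevertheless hold for generic masses and speeds. To my knowledge, the best results so far are the following.

- Deng–Ionescu–Pausader [DIP] treated the Euler–Maxwell system for electrons. Their energy estimate uses a special property of that system: its resonant interactions gain a derivative.
- Zhu [Z1] treated $G=0$ with $Q$ a quadratic form in $u$ alone, assuming that for all indices
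$$b_\alpha\ne b_\beta+b_\gamma,\qquad (c_\alpha-c_\beta)(c_\alpha^2b_\beta-c_\beta^2b_\alpha)\ge0.\tag{1.2}$$

The second condition in (1.2) fails on an open set of parameters. Zhu asked whether it can be removed, and whether quasilinear terms can be allowed. An example of norm growth when the first condition fails is given in [Z2].

### New results

A *type* is a pair $p=(\alpha,\pm)$. Put $\Lambda_p(\xi)=\pm(b_\alpha^2+c_\alpha^2|\xi|^2)^{1/2}$ and $\hat c_p=\pm c_\alpha$. Given three types and frequencies with $\xi_1+\xi_2+\xi_3=0$, write
$$\Lambda_i=\Lambda_{p_i},\qquad \tau_i=\Lambda_i(\xi_i),\qquad v_i=\nabla\Lambda_i(\xi_i),\qquad \Phi=\tau_1+\tau_2+\tau_3,$$
and let $b_i,c_i$ be the corresponding masses and speeds. We use two hypotheses.

**(NR)** There is no such triple with $\Phi=0$ and $v_1=v_2=v_3$.

**(H)** The system is hyperbolic with constant multiplicities. Precisely, for small $\mathbf u$ and $|\xi|=1$, near each number $\pm c_\alpha$ there is a real $\tau$ for which the kernel of
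$$\tau^2+\tau\sum_kG^{0k}\xi_k-\operatorname{diag}(c_1^2,\dots,c_d^2)-\sum_{j,k\ge1}G^{jk}\xi_j\xi_k$$
has dimension $\#\{\beta:c_\beta=c_\alpha\}$.

Condition (H) holds for **every** $G$ when the speeds are distinct, because simple real roots of a real polynomial stay real. It also holds for all speeds when the $G^{jk}$ are scalar, in particular for all semilinear systems.

Let $\Omega=x_1\partial_2-x_2\partial_1$, $Z=(\partial_1,\partial_2,\Omega)$, and $\|f\|_{\mathcal H^N}=\sum_{|\beta|\le N}\|Z^\beta f\|_{L^2}$.

**Theorem 1.** *Assume (NR) and (H). For every sufficiently large $N$ there is $\varepsilon_0>0$ with the following property. If*
$$\varepsilon:=\|\mathbf u(0)\|_{\mathcal H^N}+\|\log^{100}(2+|x|)\,\mathbf u(0)\|_{L^2}\le\varepsilon_0,$$
*then (1.1) has a unique global solution, and*
$$\|\mathbf u\|_{L^\infty_t\mathcal H^N}+\|\mathbf u\|_{L^2_tL^\infty_x}\lesssim\varepsilon .$$
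*There are solutions $u^\pm$ of the linear system such that $\|\mathbf u(t)-\mathbf u^\pm(t)\|_{\mathcal H^{N-1}}\to0$ as $t\to\pm\infty$.*

**Theorem 2.** *If (NR) fails, there is a system (1.1) with $G=0$ and a single quadratic term $u_\alpha u_\beta$ with the following property. For every $N$, there are data with $\|\mathbf u(0)\|_{\mathcal H^N}+\|\langle x\rangle^{1/5}\mathbf u(0)\|_{L^2}$ arbitrarily small and $\sup_{t>0}\|\mathbf u(t)\|_{L^2}=\infty$.*

Condition (NR) is explicit.

**Lemma 1.1.** *Put $k_i=c_i^{-2}$. Then (NR) fails exactly when $b_\alpha=b_\beta+b_\gamma$ for some indices, or when three components, labelled so that $c_1>c_2>c_3$, satisfy*
$$\frac{b_2^2}{k_3-k_1}=\frac{b_1^2}{k_3-k_2}+\frac{b_3^2}{k_2-k_1},\qquad b_1(k_2-k_1)>b_3(k_3-k_2).\tag{1.3}$$
*Moreover, (1.2) implies (NR).*

*Proof.* A common velocity $v$ means that $\xi_i=k_i\tau_iv$ and $\tau_i^2(1-k_i|v|^2)=b_i^2$. For $v=0$, the equation $\Phi=0$ is a mass resonance.

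For $v\ne0$ we need $\sum\tau_i=\sum k_i\tau_i=0$. This is again a mass resonance if all three speeds agree, and it is impossible if exactly two agree. Otherwise $(\tau_i)$ is proportional to $(k_3-k_2,k_1-k_3,k_2-k_1)$. One can then solve for $|v|$ and the proportionality factor exactly when the points $(k_i,b_i^2/\tau_i^2)$ lie on a line of negative slope. This is (1.3).

In the last case $k_2|\tau_2|=k_1|\tau_1|+k_3|\tau_3|$. But (1.2) gives $k_3b_3\ge k_2b_2$, and hence $k_3|\tau_3|>k_2|\tau_2|$. ∎

Thus, **for $(b,c)$ outside a proper algebraic set, Theorem 1 applies to every system (1.1)**. This confirms Deng's expectation. It also answers Zhu's questions: quasilinear terms are allowed under (H), and the second condition in (1.2) can be replaced by the exclusion of the hypersurface (1.3). With at most two speeds, that condition can simply be dropped.

We do not treat repeated speeds when (H) fails, and we do not decide the behaviour of rapidly decaying data on (1.3).

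### Method

We use no pointwise decay rate for the nonlinear solution. With one angular derivative, the interaction of three $L^2$ waves during $[T,2T]$ is bounded by a power of $\log T$. It gains a power of $T$ if one wave is localized (§3). Logarithmic localization therefore suffices, however often resonances are iterated.

These estimates lose derivatives. To recover them, we observe that a very high frequency wave resonates with a low frequency wave only if it outruns it radially. An energy flux argument then shows that the low frequency wave is absolutely integrable along the relevant curves (§4). This yields a microlocal ghost weight for the resonant terms (§5). Normal forms handle the other terms (§6).

Ghost weights are due to Alinhac [Al], and normal forms to Shatah [Sh]. The use of $\Omega$ in this problem comes from [De, DIP], and Proposition 3.2 is a relative of the $L^2$ lemma of [DIP]. Closing quasilinear energy estimates by transversality is in the spirit of Ifrim–Tataru [IT].

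## 2. Preliminaries

We assume (NR) and (H) until §9. We choose even integers $K\ll s$, and then $N\gg s$. **Exponents denoted by $C$ depend only on the masses and speeds.** Implicit constants may also depend on $K,s,N,G,Q$.

The numbers $\lambda,\nu$ are dyadic and at least a large constant $\lambda_0(b,c)$. Let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. Put $\chi_R=\chi(\cdot/R)$ and $P_{\le\lambda}=\chi_\lambda(D)$. The dyadic pieces are $P_\lambda$, with $P_{\lambda_0}=P_{\le\lambda_0}$.

We write $\|\cdot\|$ for the $L^2_x$ norm. *Spectrum* means support of the spatial Fourier transform. A *free wave* of type $p$ is $e^{-it\Lambda_p}f$.

We use two algebraic facts.

**(A1)** Let $\mathcal K_\lambda$ be an increasing semialgebraic family of compact sets. A positive continuous semialgebraic function is at least $\lambda^{-C}$ on $\mathcal K_\lambda$. Indeed, its minimum is a positive semialgebraic function of $\lambda$ [BCR, §2.6].

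**(A2)** If a polynomial of degree at most four in one variable has a coefficient of modulus at least $\kappa$, then the part of a fixed bounded interval where its modulus is at most $\eta$ has measure $O((\eta/\kappa)^{1/4})$. This is the Remez inequality.

We place the initial time at $t=2$. Throughout, $T=2^m$ with $m\ge1$, and $I\subset[T,2T]$ is an interval. The standard dispersive estimate and the $TT^*$ argument give
$$\|e^{-it\Lambda_p}f\|_{L^\infty}\lesssim\langle t\rangle^{-1}\|f\|_{W^{4,1}},\qquad \|e^{-it\Lambda_p}f\|_{L^2([T/2,3T];L^\infty)}\lesssim m^{1/2}\|f\|_{H^2}.\tag{2.1}$$

With $f=1_Ie^{it\Lambda_p}w$, define
$$\|w\|_{X_p(I)}=\|f\|_{L^\infty L^2}+\sup_{h\ge1}h^{-1/2}\|f(\cdot+h)-f\|_{L^2(\mathbb R;L^2)},\qquad \|w\|_{X^k_p}=\sum_{|\beta|\le k}\|Z^\beta w\|_{X_p}.$$
We omit the type when it is clear. Restrictions to subintervals and bounded Fourier multipliers are bounded on $X$. Complex conjugation reverses the sign of the type.

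Call $w'$ a *test wave* on an interval $J\subset I$ if $\|w'\|_{X_p(J)}+\|(\partial_t+i\Lambda_p)w'\|_{L^2(J;L^2)}\le1$.

**Lemma 2.1.** *(a) For $0<\kappa\le1$ there is a decomposition, commuting with $Z$,*
$$1_Iw=\int_{|\theta|\le\kappa}e^{it\theta}e^{-it\Lambda_p}f_\theta\,d\theta+w_{>\kappa},$$
*where $\int\|f_\theta\|\,d\theta\lesssim m\|w\|_X$ and $\|w_{>\kappa}\|_{L^2L^2}\lesssim\kappa^{-1/2}\|w\|_X$.*

*(b) $\|w\|_{L^2(I;L^\infty)}\lesssim m^{3/2}\|(1-\Delta)w\|_X$.*

*(c) With the supremum taken over $J\subset I$ and test waves $w'$ on $J$,*
$$\|w\|_{X_p(I)}\lesssim\inf_{t\in I}\|w(t)\|+\sup\Big|\int_J\langle(\partial_t+i\Lambda_p)w,w'\rangle dt\Big|.$$

*Proof.* (a) Let $f_\theta$ be the time Fourier transform of $f$. Apply Plancherel and average over $h\in[1/\kappa,2/\kappa]$ to get
$$\int_{|\theta|>\kappa}\|f_\theta\|^2d\theta\lesssim\kappa^{-1}\|w\|_X^2.$$
Each dyadic shell in $1/T\le|\theta|\le1$ therefore contributes $O(\|w\|_X)$ to $\int\|f_\theta\|d\theta$. So does $|\theta|\le1/T$, since $\|f_\theta\|\lesssim T\|w\|_X$.

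(b) Use (a) with $\kappa=1$, then (2.1) and Sobolev embedding.

(c) Testing against free waves bounds $\|w\|_{L^\infty L^2}$. Next pair $h^{-1/2}(f(\cdot+h)-f)$ with a unit vector $g\in L^2L^2$. The result is the pairing of $\partial_tf$ with $\tilde g(t)=h^{-1/2}\int_{t-h}^tg$. We have
$$\|\tilde g\|_{L^\infty L^2}\le1,\qquad\|\tilde g\|_{L^2L^2}\le h^{1/2},\qquad\|\partial_t\tilde g\|_{L^2L^2}\le2h^{-1/2}.$$
So $e^{-it\Lambda_p}\tilde g$ is a bounded multiple of a test wave. The jumps of $f$ at the ends of $I$ contribute $O(\|w\|_{L^\infty L^2})$. ∎

## 3. Two trilinear estimates

Fix $\varrho\in C_c^\infty((1/2,3))$ equal to $1$ on $[1,2]$. In both proofs we extend functions in $X(I)$ by zero, insert $\varrho(t/T)$, and integrate over all times.

**Proposition 3.1.** *If $u_1,u_2,u_3$ have spectrum in $|\xi|\le\lambda$, then for any three types*
$$\Big|\int_I\!\int u_1u_2u_3\,dx\,dt\Big|\lesssim\lambda^Cm^4\|u_1\|_{X^1}\|u_2\|_X\|u_3\|_X.$$

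*Proof.* **Step 1: geometry.** Put $\rho_i=|\xi_i|$, so that $\rho_i^2=(\tau_i^2-b_i^2)/c_i^2$. By Heron's formula,
$$A:=4|\xi_1\wedge\xi_2|^2=2\sum_{i<j}\rho_i^2\rho_j^2-\sum_i\rho_i^4$$
is a polynomial of degree four in $(\tau_1,\tau_2,\tau_3)$. It satisfies $\partial_{\tau_1}A=-8c_1^{-2}\tau_1\,\xi_2\cdot\xi_3$, and cyclically.

Suppose $A=0$ and these three derivatives are equal. Write $\xi_i=r_ie$ with $|e|=1$. If one $r_i$ vanishes, the equalities force all of them to vanish. Otherwise $\partial_{\tau_i}A=-8r_1r_2r_3/(v_i\cdot e)$. In both cases $v_1=v_2=v_3$. By (NR) and (A1), there is $\kappa=\lambda^{-C}$ such that
$$|\Phi|+A+\max_{j,k}|(\partial_{\tau_j}-\partial_{\tau_k})A|\ge6\kappa\qquad\text{when all }\rho_i\le\lambda.\tag{3.1}$$

**Step 2: reduction to free waves.** Apply Lemma 2.1(a) with this $\kappa$ to the three factors in turn. Terms containing a remainder $(u_i)_{>\kappa}$ are bounded in $L^2L^2\times L^2L^\infty\times L^\infty L^2$, at a cost $\lambda^Cm^{5/2}$. The three superpositions cost $m^3$. It remains to prove, for $|\theta|\le3\kappa$, that
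$$\int T\big|\hat\varrho(T(\Phi-\theta))\big|\prod_i|\hat f_i(\xi_i)|\,d\xi_1d\xi_2\lesssim\lambda^Cm\,\|f_1\|_{\mathcal H^1}\|f_2\|\|f_3\|.\tag{3.2}$$

Where $|\Phi|\ge4\kappa$, the kernel is $O(1/\kappa)$, and Cauchy–Schwarz suffices. Where $A\le T^{-16}$, either $|\xi_1|\le T^{-4}$, or $\xi_2$ lies in a strip of area $O(\lambda T^{-4})$ determined by $\xi_1$. Cauchy–Schwarz again suffices, with the kernel bounded by $O(T)$.

**Step 3: the main region.** Let $F_1(\tau_1)$ be the supremum of $|\hat f_1|$ on the circle $\Lambda_1=\tau_1$. Let $F_2,F_3$ be the corresponding angular $L^2$ norms. Sobolev embedding on the circle gives
$$\prod_i\|F_i\|_{L^2(\mathbb R)}\lesssim\|f_1\|_{\mathcal H^1}\|f_2\|\|f_3\|.$$

Parametrize the triangle $(\xi_1,\xi_2,\xi_3)$ by its side lengths, its orientation, and a rotation angle $\vartheta$. Then
$$d\xi_1d\xi_2=2A^{-1/2}d\vartheta\prod_i\rho_id\rho_i,\qquad \rho_id\rho_i=c_i^{-2}|\tau_i|\,d\tau_i.$$
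Apply Cauchy–Schwarz in $\vartheta$. The kernel in (3.2) has integral $O(1)$ in $\Phi$. It therefore suffices to show, on each plane $\sum\tau_i=\Phi$ with $|\Phi|\le4\kappa$, that
$$\iint_{A\ge T^{-16}}A^{-1/2}F_1F_2F_3\,d\tau_1d\tau_2\lesssim\lambda^Cm\prod_i\|F_i\|_{L^2}.$$

The part $A\ge\kappa$ is immediate. For $\eta\le\kappa$, (3.1) shows that the part $\eta/2<A\le\eta$ is covered by the sets
$$E_i=\{|A|\le\eta,\ |(\partial_{\tau_j}-\partial_{\tau_k})A|\ge\kappa\},\qquad\{i,j,k\}=\{1,2,3\}.$$
Since $A$ has degree four, $E_i$ meets each line $\tau_i=\text{const}$ in measure $O(\eta/\kappa)$. Hence
$$\iint_{E_i}F_1F_2F_3\le\Big(\iint_{E_i}F_i^2\Big)^{1/2}\|F_j\|_{L^2}\|F_k\|_{L^2}\lesssim(\eta/\kappa)^{1/2}\prod_l\|F_l\|_{L^2}.$$
The factor $\eta^{1/2}$ cancels $A^{-1/2}$, and there are $O(m)$ dyadic values of $\eta$. ∎

**Proposition 3.2.** *If $u_2,u_3$ have spectrum in $|\xi|\le\lambda$, then*
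$$\Big|\int_I\!\int(e^{-it\Lambda_1}g)\,u_2u_3\,dx\,dt\Big|\lesssim\lambda^CT^{-1/40}\|g\|_{L^1}\|u_2\|_X\|u_3\|_X.$$

*Proof.* Replace $g$ by $P_{\le2\lambda}g$. By Minkowski's inequality and translation invariance, we may then take $\hat g=\chi_{2\lambda}$. Thus $u_1=e^{-it\Lambda_1}g$ is $O(\lambda^4/T)$. Put $\eta=T^{-1/4}$. We may assume that $T$ exceeds a large fixed power of $\lambda$, since otherwise the claim is trivial.

Apply Lemma 2.1(a) to $u_2,u_3$ with $\kappa=\eta$. The remainders contribute $O(\lambda^4T^{-1/2}\eta^{-1/2}m)$. At a cost $m^2$, we may therefore assume $u_i=e^{it\theta_i}e^{-it\Lambda_i}f_i$ with $|\theta_i|\le\eta$, for $i=2,3$.

**Step 1: localization.** Use a smooth frequency partition to write $u_i=\sum_ku_{i,k}$, where $k\in\eta\mathbb Z^2$ and the pieces have spectrum within $O(\eta)$ of $k$. Write $v_i(k)=\nabla\Lambda_i(k)$. Only $O((\lambda/\eta)^4)$ triples contribute, namely those with $|k_1+k_2+k_3|\lesssim\eta$. By the decay of $\hat\varrho$, we may also require $|\sum\Lambda_i(k_i)|\lesssim\eta$.

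We have $|u_{1,k}|\lesssim\lambda^4/T$. Since $\eta^2T=T^{1/2}$, nonstationary phase gives $u_{1,k}=O(T^{-100})$, at the times considered, outside
$$S_k=\{(t,x):T/2\le t\le3T,\ |x/t-v_1(k)|\le C\eta\}.$$
These sets have overlap $O(\lambda^C)$, because $|v_1(k)-v_1(k')|\gtrsim\lambda^{-3}|k-k'|$.

By (NR) and (A1), every remaining triple has $|v_1(k_1)-v_j(k_j)|\ge\lambda^{-C}$ for $j=2$ or $j=3$. By symmetry, consider the triples with $j=2$. For fixed $k_2$, let $S$ be the union of the corresponding $S_{k_1}$. We claim that
$$\iint_S|u_{2,k_2}|^2\lesssim\lambda^C\eta^{1/4}T\|f_{2,k_2}\|^2.\tag{3.3}$$
The overlap bound also gives $\sum_{k_1,k_3}\iint_{S_{k_1}}|u_{3,k_3}|^2\lesssim\lambda^CT\|f_3\|^2$. Cauchy–Schwarz then bounds the sum over triples by $\lambda^C\eta^{1/8}\|f_2\|\|f_3\|$. This suffices, since $m^2T^{-1/32}\lesssim T^{-1/40}$.

**Step 2: proof of (3.3).** Put $\xi_2=k_2$. The kernel propagating $f_{2,k_2}$ has $L^1$ norm $O(T^{-100})$ outside $|x-tv_2|\le C\eta T$. By unitarity and Fubini, it suffices to show that, for each $x_0$, the set
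$$\{t\in[T/2,3T]:\ |v_2+x_0/t-v_1(k_1)|\lesssim\eta\text{ for one of the relevant }k_1\}\tag{3.4}$$
has measure $O(\lambda^C\eta^{1/4}T)$. If this set is nonempty, then $\lambda^{-C}\lesssim|x_0|/T\lesssim1$, and the line $v_2+\mathbb Rx_0$ meets the disc $|v|\le c_1$.

Put $\varkappa=c_3^2/c_1^2$, $M=\tau_2^2-c_3^2|\xi_2|^2-b_3^2$, and $\mathsf d(v)=1-|v|^2/c_1^2$. A resonance satisfies $(\tau_1+\tau_2)^2=c_3^2|\xi_1+\xi_2|^2+b_3^2$. Substitute $\xi_1=\tau_1v_1/c_1^2$, and eliminate $\tau_1$ using $\tau_1^2=b_1^2/\mathsf d(v_1)$. This gives $\Pi(v_1)=0$, where
$$\Pi(v)=\big[b_1^2(1-\varkappa)+(\varkappa b_1^2+M)\mathsf d(v)\big]^2-4b_1^2\,\mathsf d(v)(\tau_2-\varkappa v\cdot\xi_2)^2.$$
For approximate resonances, the same calculation gives $|\Pi(v_2+x_0/t)|\lesssim\lambda^C\eta$ on (3.4).

The polynomial $\Pi$ does not vanish identically on any line through $v_2$ that meets $|v|\le c_1$:

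- If $\varkappa\ne1$, it is nonzero at a point where $\mathsf d=0$.
- If $\varkappa=1$, then $\Pi=\mathsf d\,[(b_1^2+M)^2\mathsf d-4b_1^2(\tau_2-v\cdot\xi_2)^2]$. Since $\mathsf d<0$ far out on the line, vanishing would force $\tau_2-v\cdot\xi_2\equiv0$ on it. But $\tau_2-v_2\cdot\xi_2=b_2^2/\tau_2\ne0$.

By (A1), the polynomial $\rho\mapsto\Pi(v_2+\rho x_0/|x_0|)$ has a coefficient of modulus at least $\lambda^{-C}$. Apply (A2) with $\rho=|x_0|/t$, noting that $|dt|\lesssim\lambda^CT|d\rho|$. ∎

## 4. Background waves

Fix $T_*<\infty$ and put $I_m=[2^m,2^{m+1}]\cap[2,T_*]$. All estimates will be uniform in $T_*$.

A *background wave* of type $p$ and size $\epsilon$ is a function $a$ that has, on each $I_m$, a decomposition $a=e^{-it\Lambda_p}g_m+r_m$ with
$$\operatorname{supp}g_m\subset\{|x|\le8T^{1/100}\},\qquad\|g_m\|_{\mathcal H^s}\le\epsilon,\qquad\|r_m\|_{X^s_p(I_m)}\le\epsilon m^{-20}.\tag{4.1}$$
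In particular $\|g_m\|_{W^{s,1}}\lesssim\epsilon T^{1/100}$. By (2.1) and Lemma 2.1(b),
$$\|a\|_{L^2(I_m;W^{s-4,\infty})}\lesssim\epsilon T^{-1/4}+m^{3/2}\|r_m\|_{X^s}.\tag{4.2}$$

The next lemma shows that the part of $a$ that resonates with a given velocity is integrable along curves of about that velocity.

**Lemma 4.1.** *Let $\sigma=\lambda^{-4}$, $|\zeta_0|\le3\lambda$, and $|v_0|\le\max c_\alpha$. Suppose that*
$$|\Lambda_p(\zeta_0)-v_0\cdot\zeta_0|\le\sigma.$$
*Let $\varphi$ be a smooth bump adapted to the ball $B(\zeta_0,\sigma^4)$, and put $a'=\varphi(D)P_\lambda a$. Then every Lipschitz curve $\gamma$ with $|\dot\gamma-v_0|\le\sigma$ satisfies*
$$\int_2^{T_*}|a'(t,\gamma(t))|\,dt\lesssim\lambda^{C-s}\epsilon.$$

*Proof.* Let $b,c$ be the mass and speed of $p$. The hypothesis forces $|\zeta_0|\gtrsim1$. Put $v_1=\nabla\Lambda_p(\zeta_0)$ and $e=v_1/|v_1|$, so that $1\lesssim|v_1|<c$. Then
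$$v_0\cdot e\ge\frac{|\Lambda_p(\zeta_0)|-\sigma}{|\zeta_0|}\ge c+C^{-1}\lambda^{-2}.$$
Since $\lambda_0$ is large,
$$\dot\gamma\cdot e'\ge c+\lambda^{-3}\qquad\text{for all unit vectors }e'\text{ with }|e'-e|\le\sigma.\tag{4.3}$$
In particular $\int\langle\gamma\rangle^{-3}dt\lesssim1$ and $\int_{I_m}\langle\gamma\rangle^{-1}dt\lesssim m$.

**Step 1: a flux estimate.** We claim that $w=e^{-it\Lambda_p}\varphi(D)g$ satisfies
$$\int_2^{T_*}\langle\gamma(t)\rangle\,|w(t,\gamma(t))|^2dt\lesssim\lambda^C\|g\|_{\mathcal H^2}^2.\tag{4.4}$$
Times with $|\gamma|\le1$ are handled by Sobolev embedding.

Let $\mathcal C_\pm=\{x:|x/|x|\mp e|\le\sigma\}$. Outside these cones, $|x\wedge\zeta|\gtrsim\sigma|x|$ on the support of $\varphi$. Integrate by parts twice with $\Omega_\zeta$, which annihilates $\Lambda_p$. This gives $|w|\lesssim\lambda^C\langle x\rangle^{-2}\|g\|_{\mathcal H^2}$, which suffices.

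If $\gamma(t)$ and $\gamma(t')$ lie in the same cone, (4.3) gives $\big||\gamma(t)|-|\gamma(t')|\big|\ge c|t-t'|$. So the part of the curve in that cone lies on a graph $t=\vartheta(|x|)$, with $\vartheta$ bounded and $c^{-1}$-Lipschitz on $[0,\infty)$. The energy flux density through this graph is
$$|w_t|^2+c^2|\nabla w|^2+b^2|w|^2+2c^2\vartheta'\operatorname{Re}(\bar w_t\,\partial_{|x|}w)\ge b^2|w|^2.$$
Apply energy conservation to $w$ and $\Omega w$, followed by Sobolev embedding on circles:
$$\int_0^\infty\sup_{|x|=\rho}|w(\vartheta(\rho),x)|^2\rho\,d\rho\lesssim\|\varphi(D)g\|_{\mathcal H^2}^2.$$
Since $|dt|\le|d\rho|/c$, this proves (4.4).

Now use Lemma 2.1(a) with $\kappa=1$. Bound its remainder by the weighted Sobolev inequality $\langle x\rangle^{1/2}|f(x)|\lesssim\|f\|_{\mathcal H^2}$. Together with (4.4) and Cauchy–Schwarz, this gives
$$\int_{I_m}|\varphi(D)P_\lambda r_m(t,\gamma(t))|\,dt\lesssim\lambda^{C-s}m^{3/2}\|r_m\|_{X^s},$$
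which is summable in $m$.

**Step 2: the localized parts.** Let $E=\{t\ge2:|\gamma(t)-tv_1|\le\sigma t\}$. If $t<t'$ belong to $E$, then (4.3) gives $\lambda^{-3}(t'-t)\le2\sigma t'$, so $t'\le2t$. Thus $E$ meets at most three intervals $I_m$. Also $|\gamma(t)|\gtrsim t$ on $E$, so $\int_E\langle\gamma\rangle^{-1}\lesssim1$. By (4.4), the waves generated by the $g_m$ contribute $O(\lambda^{C-s}\epsilon)$ on $E$.

On $I_m\setminus E$ we have
$$|e^{-it\Lambda_p}\varphi(D)P_\lambda g_m(\gamma(t))|\lesssim\lambda^{C-s}T^{-2}\|(1-\Delta)^{s/2}g_m\|_{L^1}.$$
For $T\le\lambda^5$ this is trivial. Otherwise $|\gamma(t)-x'-tv_1|\ge\sigma T/2$ for $x'\in\operatorname{supp}g_m$, and we integrate by parts twice in the kernel. These bounds can be integrated over $I_m$ and summed in $m$. ∎

**Standing assumptions for §§5–7.** We are given a finite family of background waves of small size $\epsilon$. Put $\mathfrak a(t)=\sum_a\|a(t)\|_{W^{s-4,\infty}}$. By (4.1) and (4.2), $\|\mathfrak a\|_{L^2\cap L^\infty}\lesssim\epsilon$. We assume that each member $a$, of type $p$, satisfies
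$$\|(\partial_t+i\Lambda_p)a\|_{W^{s-6,\infty}}\lesssim\mathfrak a^2.\tag{4.5}$$

Let $y(t,x)$ be a real vector whose components are finite sums of order zero Fourier multipliers applied to these waves. Let $h_p(y,\xi)$ be real symbols of order one, smooth in $y$, vanishing at $y=0$, and depending on $p$ only through $\hat c_p$. With Weyl quantization, put
$$H_p=\operatorname{Op}\big(h_p(y(t,x),\xi)\big),\qquad L_p=\partial_t+i\Lambda_p+iH_p.$$
We use the standard $S_{1,0}$ calculus, which requires only a fixed finite number of derivatives.

## 5. Microlocal ghost weights

Let $\phi$ be $|\check\chi_{1/4}|^2*\langle x\rangle^{-3}$, normalized to have integral one. Its spectrum lies in the unit ball, $\phi\sim\langle x\rangle^{-3}$, and $|\partial^\beta\phi|\lesssim\phi$.

Let $0<\sigma\le\lambda_0^{-4}$. A *$(\sigma,v_0)$-weight* is a pair
$$q=\phi*_xq_0,\qquad\mu=(\partial_t+v_0\cdot\nabla)q,$$
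where $q_0$ is Lipschitz on $\mathbb R^{1+2}$ and
$$0\le q_0\le1,\qquad\sigma|\nabla q_0|\le(\partial_t+v_0\cdot\nabla)q_0\le1.$$
Then $0\le q,\mu\le1$, and
$$\mu(t,x)\lesssim\langle x-x'\rangle^3\mu(t,x'),\qquad|\partial_x^\beta\mu|+\sigma|\partial_x^\beta\nabla q|\lesssim\mu.\tag{5.1}$$
At each time, $\mu$ is either positive or identically zero. In the second case $q$ is constant in $x$, and the fixed-time estimates below are trivial.

**Lemma 5.1.** *In the setting of Lemma 4.1, there is a $(\sigma,v_0)$-weight with $|a'|\lesssim\lambda^{C-s}\epsilon\,\mu$.*

*Proof.* Extend $a'$ by zero in time, and define
$$q_1(t,x)=\sup\Big\{\int_{-\infty}^t|a'(t',\gamma(t'))|\,dt':\ \gamma(t)=x,\ |\dot\gamma-v_0|\le\sigma\Big\}.$$
Lemma 4.1 gives $q_1\lesssim\lambda^{C-s}\epsilon$. The class of curves is translation invariant, and $a'=P_{\le2\lambda}a'$. So the same curve estimate holds for $\nabla a'$, and $q_1$ has Lipschitz constant $O(\lambda^{C-s}\epsilon)$ in $x$. The same holds in $t$, by extending or shortening curves and using $|a'|\lesssim\lambda^{C-s}\epsilon$.

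Extending a curve by a segment gives $(\partial_t+v\cdot\nabla)q_1\ge|a'|$ almost everywhere, for all $|v-v_0|\le\sigma$. Hence
$$(\partial_t+v_0\cdot\nabla)q_1\ge|a'|+\sigma|\nabla q_1|.$$
Divide $q_1$ by a large multiple of $\lambda^{C-s}\epsilon$ to obtain $q_0$. Finally, $a'=P_{\le2\lambda}a'$ implies $|a'|\lesssim\lambda^2\phi*|a'|$. ∎

The Calderón–Vaillancourt theorem [CV] bounds the $L^2$ norm of an operator with amplitude $A(x,x',\xi)$ by the suprema of finitely many derivatives of $A$. Growth of order $\langle x-x'\rangle^3$ is allowed, by integration by parts in $\xi$. With (5.1), this has two consequences.

**(W1)** Fourier multipliers with bounded derivatives are bounded on $L^2(\mu\,dx)$, uniformly in the weight.

**(W2)** If $\nabla_\xi h$ and its derivatives up to a fixed order are bounded by $M$, then
$$\|\mu^{-1/2}[\operatorname{Op}(h),q]w\|\lesssim M\sigma^{-1}\|\mu^{1/2}w\|.$$

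For (W2), write $q(x)-q(x')=(x-x')\cdot\int_0^1\nabla q(x'+\theta(x-x'))\,d\theta$, and convert $x-x'$ into a $\xi$-derivative.

For a unit vector $\omega$, put
$$\Gamma_\omega(\eta)=\{|\xi|\ge1/\eta,\ |\xi/|\xi|-\omega|\le\eta\}.$$
For small $\eta$, its unit neighbourhood lies in $\Gamma_\omega(3\eta)$. Fix cutoffs $0\le\psi_{\omega,\eta}\le1$, equal to $1$ on $\Gamma_\omega(\eta)$, supported in $\Gamma_\omega(2\eta)$, and satisfying $|\partial^\beta\psi_{\omega,\eta}|\lesssim(\eta|\xi|)^{-|\beta|}$.

**Lemma 5.2.** *Let $(q,\mu)$ be a $(\sigma,\hat c_p\omega)$-weight, and let $w$ have spectrum in $\Gamma_\omega(2\sigma^2)$. Then*
$$\|\mu^{-1/2}([L_p,q]-\mu)w\|\le\tfrac12\|\mu^{1/2}w\|+O(\sigma^{-1}\mathfrak a\|w\|),\tag{5.2}$$
$$\|\mu^{1/2}w\|_{L^2L^2}^2\lesssim\sigma^{-2}\|w\|_{L^\infty L^2}^2+\Big|\int_2^{T_*}\langle L_pw,qw\rangle dt\Big|,\tag{5.3}$$
$$\|\mu^{1/2}w\|_{L^2(I;L^2)}+\|qw\|_{X_p(I)}\lesssim m\|w\|_{X_p(I)}.\tag{5.4}$$

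*Proof.* We prove (5.2) for spectrum in the larger set $\Gamma_\omega(6\sigma^2)$. The spectra of $w$ and $qw$ then lie in $\Gamma_\omega(18\sigma^2)$. In the commutator we may replace $\Lambda_p$ by $\hat c_p\omega\cdot\xi+r(\xi)$, where
$$r=(\Lambda_p-\hat c_p\omega\cdot\xi)\,\psi_{\omega,18\sigma^2}.$$
On the support of $r$, the first factor is $O(\sigma^4|\xi|)$ and its derivatives of positive order are $O(\sigma^2)$. Thus $|\partial^\beta r|\lesssim\sigma^2$ for $|\beta|\ge1$. The linear symbol and $\partial_t$ together produce $\mu$. By (W2), $r$ contributes $O(\sigma)\|\mu^{1/2}w\|$, and $H_p$ contributes the last term of (5.2).

Estimate (5.3) follows by integrating
$$\frac d{dt}\langle qw,w\rangle=\langle[L_p,q]w,w\rangle+2\operatorname{Re}\langle L_pw,qw\rangle.$$
The same argument without $H_p$ gives
$$\|\mu^{1/2}e^{-it\Lambda_p}g\|_{L^2(\mathbb R;L^2)}\lesssim\|g\|\tag{5.5}$$
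for $g$ with spectrum in $\Gamma_\omega(6\sigma^2)$. Lemma 2.1(a) now bounds the first term of (5.4).

For the second term, put $\mathcal Q(t)=e^{it\Lambda_p}q(t)e^{-it\Lambda_p}$. Let $g$ have spectrum in $\Gamma_\omega(2\sigma^2)$. By (5.2) without $H_p$, duality, and (5.5),
$$\|(\mathcal Q(t+h)-\mathcal Q(t))g\|^2\lesssim\int_t^{t+h}\|\mu^{1/2}e^{-it'\Lambda_p}g\|^2dt'.$$
The integral of the right side over $t\in\mathbb R$ is $O(h\|g\|^2)$. Apply Lemma 2.1(a) with $\kappa=1/h$. For $f=1_Ie^{it\Lambda_p}w$, we get
$$\|(\mathcal Q(t+h)-\mathcal Q(t))f(t)\|_{L^2L^2}\lesssim mh^{1/2}\|w\|_X.$$
Since $\|\mathcal Q(t)\|_{L^2\to L^2}\le1$, this proves (5.4). ∎

## 6. A trilinear estimate without derivative loss

For an interval $J\subset[2,T_*]$ and $\ell=1,2$, define
$$\begin{aligned}\|w\|_{Y_p^\ell(J)}={}&\|w\|_{L^\infty L^2}+\|L_pw\|_{L^2L^2}+\sup\sigma^K\|\mu^{1/2}\psi_{\omega,\sigma^{\ell+1}}(D)w\|_{L^2L^2}\\&+\sup_{m,\nu}m^{-\ell}\nu^{-K}\|P_{\le\nu}w\|_{X_p(J\cap I_m)}.\end{aligned}$$
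Time norms are taken over $J$. The first supremum is over all $\sigma,\omega$ and all $(\sigma,\hat c_p\omega)$-weights. By (W1), $\|w\|_{Y^2}\lesssim\|w\|_{Y^1}$.

Let $B(a,w)$ be a bilinear Fourier multiplier with symbol $\mathfrak m(\zeta,\xi)$, where $\zeta$ is the frequency of $a$. We say that it has *order zero and size $M$* if
$$|\partial_\zeta^{\beta'}\partial_\xi^\beta\mathfrak m|\le M\langle\zeta\rangle^C\langle\xi\rangle^{-|\beta|}$$
for derivatives up to a large absolute order, with $C$ fixed.

**Proposition 6.1.** *If $s$ is large enough in terms of $K$, then for any such $B$, any background wave $a$ of the family, and any types $p,p'$,*
$$\Big|\int_J\langle B(a,w),w'\rangle dt\Big|\lesssim M\epsilon\,\|w\|_{Y^2_p(J)}\|w'\|_{Y^2_{p'}(J)}.$$

*Proof.* Normalize $M$ and the two norms to one, and let $p_1$ be the type of $a$. Taking the Fourier transform of $\chi_{2\lambda}(\zeta)\mathfrak m$ in $\zeta$ gives
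$$B(P_\lambda a,w)=\int P_\lambda a(\cdot+z)\,\mathfrak m_z(D)w\,dz,\tag{6.1}$$
where the order zero seminorms of $\mathfrak m_z$ are $O(\lambda^C\langle z\rangle^{-4})$. It therefore suffices to bound each product $P_\lambda a(\cdot+z)\,\mathfrak m(D)w$, with $\mathfrak m$ a normalized order zero symbol, with constant
$$\langle z\rangle\lambda^{C+40K-s}\epsilon.\tag{6.2}$$
Put $\sigma=\lambda^{-4}$ and $\nu=\lambda^{20}$.

**Low frequencies.** For the part $P_{\le\nu}w$, we may replace $w'$ by $P_{\le4\nu}w'$. On $J\cap I_m$, use Proposition 3.2 for $g_m$ and Proposition 3.1 for $r_m$. Translation by $z$ costs $\langle z\rangle$ in $X^1$. The total is at most a constant times
$$\langle z\rangle\nu^{C+2K}\lambda^{1-s}\epsilon\sum_mm^4\big(2^{m/100-m/40}+m^{-16}\big),$$
which has the form (6.2).

It remains to treat $|\xi|\ge\nu$. Put $\Psi=\Lambda_{p_1}(\zeta)+\Lambda_p(\xi)-\Lambda_{p'}(\xi+\zeta)$.

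If $\hat c_p\ne\hat c_{p'}$, then $|\Psi|\sim|\xi|$. Call this whole contribution *nonresonant*.

If $\hat c_p=\hat c_{p'}$, partition $\zeta$ smoothly into balls $B(\zeta_0,\sigma^4)$, and $\xi/|\xi|$ into arcs of radius $\sigma^4$ with centres $\omega$. There are $O(\lambda^C)$ pieces. On each, with $v_0=\hat c_p\omega$,
$$\Psi=\Lambda_{p_1}(\zeta_0)-v_0\cdot\zeta_0+O(\lambda\sigma^4+\lambda^2/\nu),\qquad|\partial_\zeta^{\beta'}\partial_\xi^\beta\Psi|\lesssim\lambda|\xi|^{-|\beta|}.$$
Call the piece *resonant* if $|\Lambda_{p_1}(\zeta_0)-v_0\cdot\zeta_0|\le\sigma$. Otherwise it is nonresonant, and $|\Psi|\ge\sigma/2$ on it.

**Resonant pieces.** Both $\xi$ and $\xi+\zeta$ lie in $\Gamma_\omega(\sigma^3)$. Use the weight of Lemma 5.1, translated by $z$. By (W1), the integral is at most a constant times
$$\lambda^{C-s}\epsilon\,\|\mu^{1/2}\psi_{\omega,\sigma^3}(D)w\|_{L^2L^2}\|\mu^{1/2}\psi_{\omega,\sigma^3}(D)w'\|_{L^2L^2}\le\lambda^{C+8K-s}\epsilon.$$

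**Nonresonant pieces.** Let $B'$ be the piece, and let $\tilde B$ have its symbol divided by $\Psi$. Expand as in (6.1), keeping the translation in the function $a$. Then $\tilde B(a,\cdot)$ is a pseudodifferential operator with seminorms $O(\lambda^C\|P_\lambda a\|_{L^\infty})$. Its order is $-1$ if $\hat c_p\ne\hat c_{p'}$, and $0$ otherwise. We have the identity
$$\begin{aligned}\frac d{dt}\langle\tilde B(a,w),w'\rangle+i\langle B'(a,w),w'\rangle={}&\big\langle\tilde B((\partial_t+i\Lambda_{p_1})a,w)+\tilde B(a,L_pw),w'\big\rangle\\&+\langle\tilde B(a,w),L_{p'}w'\rangle\\&+i\big\langle H_{p'}\tilde B(a,w)-\tilde B(a,H_pw),w'\big\rangle.\end{aligned}$$
The last line is $O(\lambda^{C-s}\mathfrak a^2)$. Indeed, either $\tilde B$ has order $-1$, or $H_p=H_{p'}$ and the expression is a commutator of scalar operators of orders one and zero.

Integrate over $J$, using (4.5) and $\|\mathfrak a\|_{L^2\cap L^\infty}\lesssim\epsilon$. The boundary terms and all terms on the right are $O(\lambda^{C-s}\epsilon)$. This proves (6.2). ∎

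## 7. The linear estimate

Assume that $\mathbf u$ is among the components of $y$. Let $\tilde u$ be a finite collection of $\mathbb R^d$-valued functions, smooth in $t$ and Schwartz in $x$, solving
$$(\partial_t^2-c^2\Delta+b^2)\tilde u=\sum_{j,k}G^{jk}(\mathbf u)\partial_j\partial_k\tilde u+\Theta(y)(\tilde u,\partial\tilde u)+F.\tag{7.1}$$
Here $b,c$ are the diagonal matrices of masses and speeds. The smooth matrix $\Theta$ vanishes at $0$ and may couple members of the collection. Let $V$ be the vector of *half-wave components* $V_p=(\partial_t-i\Lambda_p)\tilde u_\alpha$, where $p=(\alpha,\pm)$.

**Proposition 7.1.** *If $K$ and then $s$ are large, and $\epsilon$ is small, then on $[2,T_*]$*
$$\|V\|_{L^\infty L^2}+\sup_{m,\nu}m^{-1}\nu^{-K}\|P_{\le\nu}V\|_{X(I_m)}\lesssim\mathcal E_0:=\|V(2)\|+\|F\|_{L^1L^2\cap L^2L^2}.$$

*Proof.* Call a matrix operator *admissible* if its entries are finite sums of operators $B(a,\cdot)$ of order zero and size $O(1)$, plus operators of $L^2$ norm $O(\mathfrak a^2)$. By (6.1), an admissible operator $\mathcal R$ has norm $O(\mathfrak a)$. By Proposition 6.1,
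$$\Big|\int_J\langle\mathcal Rw,w'\rangle dt\Big|\lesssim\epsilon\|w\|_{Y^2}\|w'\|_{Y^2}.\tag{7.2}$$
To verify admissibility, we split each symbol vanishing at $y=0$ into its linear part in $y$ and a remainder with seminorms $O(\mathfrak a^2)$.

**Step 1: diagonalization.** Equation (7.1) takes the form
$$(\partial_t+i\Lambda+i\operatorname{Op}(\mathsf M))V=\mathcal RV+F.\tag{7.3}$$
Here $\Lambda=\operatorname{diag}(\Lambda_p)$ and $\mathcal R$ is admissible. The symbol $\mathsf M(y,\xi)$ vanishes at $y=0$ and is homogeneous of degree one for large $\xi$.

The principal symbol $\operatorname{diag}(\hat c_p)|\xi|+\mathsf M$ is conjugate to copies of the companion matrix of the pencil in (H). It therefore has exactly one eigenvalue near each $\hat c_p|\xi|$. This eigenvalue is real and semisimple, and we write it as $\hat c_p|\xi|+h_p(y,\xi)$. The Riesz projections $\pi_{\hat c}(y,\xi)$ are smooth, and so are the $h_p$. The matrix
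$$E=\sum_{\hat c}\pi_{\hat c}(0,\xi)\pi_{\hat c}(y,\xi)$$
is the identity at $y=0$ and conjugates the principal symbol to $\operatorname{diag}(\hat c_p|\xi|+h_p)$.

Cut off $E-1$ and $h_p$ near $\xi=0$, and use these $h_p$ to define $H=\operatorname{diag}(H_p)$ and $L=\operatorname{diag}(L_p)$. Put $S=\operatorname{Op}(E-1)$ and $W=(1+S)V$. Then $S$ has norm $O(\mathfrak a)$, and
$$LW=\{\partial_tS+(1+S)\mathcal R+i\mathcal D\}V+(1+S)F,$$
where
$$\mathcal D=(\Lambda+H)(1+S)-(1+S)(\Lambda+\operatorname{Op}(\mathsf M)).$$

The operator $\mathcal D$ vanishes at $y=0$, and its principal symbol vanishes identically. Hence its linear part in $y$ and its remainder both have zero principal symbol. By Taylor's formula in $\zeta$, the linear part is a sum of order zero bilinear multipliers. By the symbolic calculus, the remainder has norm $O(\mathfrak a^2)$. Also, $\partial_tS$ is admissible by (4.5).

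Replacing $V$ by $W$ in these terms costs an operator of norm $O(\mathfrak a^2)$. Thus
$$LW=\mathcal R'W+(1+S)F,\qquad\mathcal R'\text{ admissible}.\tag{7.4}$$

Let $\mathcal E=\|W\|_{Y^1([2,T_*])}$, summed over components. It is finite because $T_*<\infty$. We estimate its four parts.

**Step 2: energy.** Since $\Lambda+H$ is symmetric, (7.2) and (7.4) give
$$\|W\|_{L^\infty L^2}^2+\|LW\|_{L^2L^2}^2\lesssim\mathcal E_0^2+\mathcal E_0\mathcal E+\epsilon\mathcal E^2.\tag{7.5}$$

**Step 3: weights.** Fix a $(\sigma,\hat c_p\omega)$-weight. Put $\psi=\psi_{\omega,\sigma^2}(D)$ and $w=\psi W_p$. Then
$$L_pw=\psi L_pW_p+i[H_p,\psi]W_p.$$
Apart from the forcing, this is $\sigma^{-C}$ times an admissible operator applied to $W$. We claim that
$$\|qw\|_{Y^2_p}\lesssim\sigma^{-K-C}\mathcal E.\tag{7.6}$$
We check the four parts of the norm.

- The $L^\infty L^2$ bound is clear.
- The bound for $L_p(qw)=qL_pw+[L_p,q]w$ follows from (5.2) and $\|\mu^{1/2}w\|_{L^2L^2}\le\sigma^{-K}\mathcal E$.
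- For another weight with parameters $\sigma',\omega'$, the spectrum of $q$ gives
$$\psi_{\omega',\sigma'^3}(D)\,qw=\psi_{\omega',\sigma'^3}(D)\,q\,\psi\,\psi_{\omega',\sigma'^2}(D)W_p.$$
Now apply (W1).
- Finally, $P_{\le\nu}(qw)=P_{\le\nu}(q\psi P_{\le4\nu}W_p)$. By (5.4), this costs one extra factor $m$, which the $Y^2$ norm allows.

By (5.3), (7.2) and (7.6),
$$\sigma^{2K}\|\mu^{1/2}w\|_{L^2L^2}^2\lesssim\|W\|_{L^\infty L^2}^2+\mathcal E_0\mathcal E+\sigma^{K-C}\epsilon\mathcal E^2.\tag{7.7}$$

**Step 4: the $X$ norms.** Let $w'$ be a test wave on $J\subset I_m$. By (5.4) and $\|HP_{\le\nu}\|_{L^2\to L^2}\lesssim\nu\mathfrak a$, we have $\|P_{\le\nu}w'\|_{Y^2(J)}\lesssim m+\nu$.

By (7.3) and (7.4), both $P_{\le2\nu}(\partial_t+i\Lambda)W$ and $P_{\le2\nu}(\partial_t+i\Lambda)V$ are, apart from the forcing, $\nu^C$ times admissible operators applied to $W$. Lemma 2.1(c) and (7.2) give
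$$\|P_{\le\nu}W\|_{X(I_m)}+\|P_{\le\nu}V\|_{X(I_m)}\lesssim\|W\|_{L^\infty L^2}+\mathcal E_0+m\nu^C\epsilon\mathcal E.\tag{7.8}$$

The exponents $C$ in (7.7) and (7.8) come from a fixed number of symbol derivatives, and do not depend on $K$ or $s$. Choose $K$ larger than these exponents, and then choose $s$ as in Proposition 6.1. We obtain
$$\mathcal E^2\lesssim\mathcal E_0^2+\mathcal E_0\mathcal E+\epsilon\mathcal E^2.$$
For small $\epsilon$, this gives $\mathcal E\lesssim\mathcal E_0$. The proposition follows from (7.8). ∎

## 8. Proof of Theorem 1

The matrix $E^*E$ from §7 is a smooth microlocal symmetrizer. The standard theory of symmetrizable hyperbolic systems [Ta, Ch. 5] gives local existence, uniqueness, and continuation while the $H^N$ norm stays small. Schwartz data give Schwartz solutions, by commuting with derivatives and spatial weights. We first consider such data, posed at $t=2$.

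Take $N\ge100s$, $N'=N-K-1$, and $n=\lfloor N/2\rfloor+1$. Let $U$ be the half-wave vector of $u$, so that $\|U\|_{\mathcal H^N}\sim\|\mathbf u\|_{\mathcal H^N}$. Put
$$f=e^{it\Lambda}U,\qquad\delta_m=U-e^{-it\Lambda}f(2^m)\quad\text{on }I_m,$$
and define
$$\begin{aligned}\mathcal M={}&\sup_{2\le t\le T_*}\Big(\|U(t)\|_{\mathcal H^N}+(\log t)^{100}\|(1-\chi_{t^2})f(t)\|\Big)\\&+\sup_m\Big(m^{-1}\|\delta_m\|_{X^{N'}(I_m)}+m^{101}\|\delta_m\|_{X(I_m)}\Big).\end{aligned}$$
This quantity is continuous in $T_*$, since $\delta_m(2^m)=0$ and the definition of $X$ uses only $h\ge1$. At $T_*=2$ it is $O(\varepsilon)$. We prove that, as long as $\mathcal M$ is small,
$$\mathcal M\lesssim\varepsilon+\mathcal M^2.\tag{8.1}$$

**Step 1: the standing assumptions hold.** Put
$$t_m=2^{\lceil m/200\rceil},\qquad g_m=\chi_{t_m^2}f(t_m),\qquad r_m=U-e^{-it\Lambda}g_m.$$
Then $g_m$ has the support required in (4.1), and $\|g_m\|_{\mathcal H^N}\lesssim\mathcal M$. Summing the increments from $t_m$ onward gives
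$$\|r_m\|_{X(I_m)}\lesssim\mathcal Mm^{-100},\qquad\|r_m\|_{X^{N'}(I_m)}\lesssim\mathcal Mm.$$
The $\mathcal H^k$ norm is equivalent to $\|(1-\Delta-\Omega^2)^{k/2}\cdot\|$, so we may interpolate:
$$\|r_m\|_{X^{n+s}}\lesssim\mathcal Mm^{-20},\qquad\|r_m\|_{X^s}\lesssim\mathcal Mm^{-98}.\tag{8.2}$$
Thus the $Z^\beta U_p$ with $|\beta|\le n$ are background waves of size $O(\mathcal M)$.

Take $y=(Z^\beta\mathbf u)_{|\beta|\le n}$. For $|\beta|\le n$, the function $(\partial_t+i\Lambda)Z^\beta U$ is a smooth function of $(y,\nabla y)$ vanishing to second order. This gives (4.5).

**Step 2: high norms.** Apply $Z^\beta$, with $|\beta|\le N$, to (1.1). Apart from $G^{jk}\partial_j\partial_kZ^\beta u$, each term on the right is a smooth function of $\mathbf u$ times at least two factors $Z^{\beta_i}\mathbf u$. These satisfy $|\beta_i|\le N$ and $\sum|\beta_i|\le N+1$, so at most one has order greater than $n$.

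Hence $(Z^\beta u)_{|\beta|\le N}$ solves a system (7.1) with $F=0$. Apply Proposition 7.1, and spend $K+1$ derivatives to sum over frequencies:
$$\|U\|_{L^\infty\mathcal H^N}+\sup_mm^{-1}\|\delta_m\|_{X^{N'}(I_m)}\lesssim\varepsilon.$$

**Step 3: spatial tails.** Fix $t$ and put $R=t^2$. On $[2,t]$, the function $\tilde u=(1-\chi_R)u$ solves a system (7.1) with $\|F\|_{L^\infty L^2}\lesssim\varepsilon/R$. Its data have energy norm $O(\varepsilon(\log t)^{-100})$.

Since $\Lambda(\xi)$ is Lipschitz, the commutators $[\Lambda,\chi_R]$ and $[e^{it\Lambda},\chi_R]$ have $L^2$ norms $O(1/R)$ and $O(t/R)$. Proposition 7.1 therefore gives
$$\|(1-\chi_R)f(t)\|\lesssim\varepsilon(\log t)^{-100}+\varepsilon t/R\lesssim\varepsilon(\log t)^{-100}.$$

**Step 4: increments.** The right side of (1.1) is a sum of quadratic terms and a cubic remainder. The remainder has $L^2$ norm $O(\mathcal M\|U\|_{W^{3,\infty}}^2)$. By (4.2) and (8.2), its $L^1(I_m;L^2)$ norm is $O(\mathcal M^3m^{-192})$.

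Each quadratic term is a product of two factors of the form $\nabla^j\Lambda_p^{-k}U_p$, with $k\in\{0,1\}$ and $j-k\le1$. Pair it with a test wave. Decompose the inputs into frequencies $\lambda_1,\lambda_2$, so that the test wave can be restricted to frequencies $O(\max\lambda_i)$. In each input, substitute $U=e^{-it\Lambda}g_m+r_m$.

Use Proposition 3.2 if a factor $g_m$ occurs, and Proposition 3.1 otherwise. The $s$ available derivatives make the frequency sums converge. By Lemma 2.1(c) and (8.2),
$$\|\delta_m\|_{X(I_m)}\lesssim\mathcal M^2\big(2^{m/100-m/40}+m^{-192}\big).$$
This proves (8.1).

**Conclusion.** By continuity, $\mathcal M\lesssim\varepsilon$ throughout the lifespan, so the solution is global. General data are limits of Schwartz data in the norm of the theorem. The corresponding solutions converge in lower Sobolev norms on bounded time intervals, and the bounds pass to the limit.

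The $L^2_tL^\infty_x$ bound follows from (4.2). Summing the increments shows that $f(t)$ converges in $L^2$, at the rate $(\log t)^{-100}$. Since $f$ is bounded in $\mathcal H^N$, it also converges in $\mathcal H^{N-1}$. Negative times follow by time reversal. ∎

## 9. Proof of Theorem 2

Let the types $p_i=(\alpha_i,\pm)$ and frequencies $\xi_i^0$ violate (NR). The three indices $\alpha_i$ cannot all agree, because $|\Lambda_p|$ is strictly subadditive. Relabel so that $\alpha_3\notin\{\alpha_1,\alpha_2\}$. Take $Q_{\alpha_3}=u_{\alpha_1}u_{\alpha_2}$, with all other nonlinear terms zero. Then $u_{\alpha_1}$ and $u_{\alpha_2}$ solve linear equations, and all solutions are global.

Let $\|\cdot\|_{\mathcal D}$ be the data norm in Theorem 2, where we may assume $N\ge2$. Suppose that all sufficiently small data give solutions of bounded energy. By homogeneity, so do all data. Polarization, complexification and the uniform boundedness principle, applied to Duhamel's formula, then give
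$$\sup_{t>0}\Big|\int_0^t\!\int w_1w_2w_3\,dx\,dt'\Big|\lesssim\|w_1\|_{\mathcal D}\|w_2\|_{\mathcal D}\|f_3\|\tag{9.1}$$
for free waves $w_i=e^{-it\Lambda_i}f_i$.

Since the velocities agree, the $\xi_i^0$ are either all nonzero or all zero. Put $k=1$ in the first case and $k=2$ in the second. For small $\eta$, take
$$\hat f_i(\xi)=\chi\big((|\xi|-|\xi_i^0|)/\eta\big).$$
The right side of (9.1) is $O(\eta^{3k/2-2/5})$.

Average the integral in (9.1) over $0\le t\le T$ and take the real part. Up to a positive constant, the result is
$$\int\frac{1-\cos(T\Phi)}{T\Phi^2}\prod_i\hat f_i(\xi_i)\,d\xi_1d\xi_2,$$
whose integrand is nonnegative.

The phase $\Phi$ and its gradient vanish on the rotation orbit of $(\xi_1^0,\xi_2^0)$. The $\eta/2$-neighbourhood of this orbit has measure comparable to $\eta^{k+2}$, and $|\Phi|\lesssim\eta^2$ there. If $T$ is a small multiple of $\eta^{-2}$, the integral is therefore at least a constant times $\eta^k$. Since $k<3k/2-2/5$, this contradicts (9.1) as $\eta\to0$. ∎
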